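\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\n}{\mathsf n}
\newcommand{\hh}{\mathsf h}
\newcommand{\p}{\mathbf p}
\newcommand{\q}{\mathbf q}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\bs}{\backslash}

\begin{document}

\title[Analytic twists beyond the exponent $6/5$]{Analytic twists of $\rm GL_3\times GL_2$ automorphic forms beyond the exponent $6/5$}
\author{Claude}
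\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix Hecke cusp forms $\pi$ for $\rm SL_3(\Z)$ and $f$ for $\rm SL_2(\Z)$. We show that for some $\delta>0$ and all $N\le t^3$,
\[
\sum_{r,n\ge1}\lambda_\pi(n,r)\lambda_f(n)e\big(t\varphi(r^2n/N)\big)V(r^2n/N)\ll t^{6/5-\delta}N^{1/2},
\]
where $\varphi(x)=c\log x$, or $\varphi(x)=cx^\beta$ with $\beta\neq0$ outside $[0.236,0.564]$. For $\varphi(x)=c\log x$ and for $0<\beta\le1/3$, Lin and Sun had obtained $t^{3/5}N^{3/4+\eps}$. It follows that $L(1/2+it,\pi\otimes f)\ll t^{6/5-\delta}$ and, under the Ramanujan--Petersson conjecture, that the coefficients of this $L$-function up to $x$ have sum $O(x^{12/17-\delta})$.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be an automorphic form on $\rm GL_m$ with coefficients $\lambda_F(n)$. A basic problem is to find cancellation in
\begin{equation}\label{general}
\sum_{n\ge1}\lambda_F(n)e\big(t\varphi(n/N)\big)V(n/N),
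\end{equation}
where $t$ is large and $N\le t^{m/2+\eps}$. The phase $\varphi(x)=c\log x$ governs the size of $L(1/2+it,F)$. The phase $\varphi(x)=cx^{1/m}$ governs the error term for $\sum_{n\le x}\lambda_F(n)$; see Friedlander--Iwaniec \cite{FI}. We recall some known cases.

$\bullet$ For $\rm GL_2$, Jutila \cite{Jut} bounded \eqref{general} by $t^{1/3}N^{1/2+\eps}$, which corresponds to the Weyl bound. Holowinsky, Munshi, Sharma and Streipel \cite{HMSS} have gone below the exponent $1/3$ for the $L$-function.

$\bullet$ For $\rm GL_3$, power savings were obtained by Munshi \cite{Mun1}, Aggarwal \cite{Agg} and Kumar--Mallesham--Singh \cite{KMS}. Aggarwal, Leung and Munshi \cite{ALM} reached the exponent $5/8$ for the $L$-function.

$\bullet$ For $\rm GL_3\times GL_2$, the first result in the $t$-aspect is due to Munshi \cite{Mun2}. Lin and Sun \cite{LS} treated $\varphi(x)=c\log x$ and $\varphi(x)=cx^\beta$ with $0<\beta\le1/3$. They bounded \eqref{general} by
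\begin{equation}\label{LSbound}
t^{3/5}N^{3/4+\eps}+t^{-9/10}N^{5/4+\eps}+t^{-9\gamma/14}N^{1+\eps}
\end{equation}
for $0<\gamma<4/5$ and $\max\{t^{8/5+2\gamma},t^{12/5+\eps}\}<N<t^{16/5}$, and deduced the exponent $27/20$ for the $L$-function. Huang \cite{Hua} made this exponent uniform in the $\rm GL_2$ spectral parameter. In the spectral aspect, Han \cite{Han} has recently obtained $9/7$, and remarks that the method should also apply in the $t$-aspect. When the $\rm GL_3$ form is self-dual, Lin, Nunes and Qi \cite{LNQ} obtained $6/5$ in the spectral aspect, using the nonnegativity of central values.

The purpose of this paper is to go below $6/5$ in the $t$-aspect, with no self-duality assumption. Let $\pi$ be a Hecke--Maass cusp form for $\rm SL_3(\Z)$, and let $f$ be a holomorphic or Maass Hecke cusp form for $\rm SL_2(\Z)$. With Hecke eigenvalues normalized as in \cite{LS}, put
\[
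\mathscr S(N)=\sum_{r,n\ge1}\lambda_\pi(n,r)\lambda_f(n)e\left(t\varphi\left(\frac{r^2n}N\right)\right)V\left(\frac{r^2n}N\right).
\]
Here $V\in C_c^\infty(1,2)$ has total variation $O(1)$ and satisfies $V^{(j)}\ll_j\triangle^j$.

\begin{theorem}\label{main}
Let $c\ne0$, and let $\varphi(x)=c\log x$, or $\varphi(x)=cx^\beta$ with $\beta\ne0$ and
\begin{equation}\label{betacond}
15\beta^2-12\beta+2>0.
\end{equation}
Assume $\triangle\le t^{2/3}$. There is $\delta=\delta(\varphi)>0$ such that, for $1\le N\le t^{16/5}$,
\[
\mathscr S(N)\ll_{\pi,f,\varphi}t^{6/5-\delta}N^{1/2}+t^{-3/10-\delta}N .
\]
\end{theorem}

\begin{remark}
(1) This is smaller by a power of $t$ than the first term of \eqref{LSbound} throughout the range $t^{12/5}\le N\le t^{16/5}$.

(2) Condition \eqref{betacond} excludes the interval from $(6-\sqrt6)/15=0.2367\ldots$ to $(6+\sqrt6)/15=0.5632\ldots$. The theorem thus covers both phases needed for the applications, and many not treated in \cite{LS}. It gives no improvement for $0.2367\ldots\le\beta\le1/3$, where our stationary phase analysis degenerates; see \eqref{det}.

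(3) The $\delta$ produced by the proof is extremely small, and we have not computed it.
\end{remark}

The smooth weight can be removed.

\begin{corollary}\label{sharp}
The bound of Theorem \ref{main} also holds when $V$ is the indicator function of a subinterval of $[1,2]$.
\end{corollary}

The logarithmic phase gives a bound for $L(s,\pi\otimes f)=\sum_{r,n}\lambda_\pi(n,r)\lambda_f(n)(r^2n)^{-s}$.

\begin{corollary}\label{subconvex}
There is an absolute constant $\delta>0$ such that
\[
L(1/2+it,\pi\otimes f)\ll_{\pi,f}(1+|t|)^{6/5-\delta}.
\]
\end{corollary}

The case $\beta=1/6$ improves the exponent $5/7-1/364=0.7115\ldots$ of \cite{LS} to below $12/17=0.7058\ldots$.

\begin{corollary}\label{partial}
There is an absolute constant $\delta>0$ such that, if $\pi$ and $f$ satisfy the Ramanujan--Petersson conjecture, then
\[
\sum_{r^2n\le x}\lambda_\pi(n,r)\lambda_f(n)\ll_{\pi,f}x^{12/17-\delta}.
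\]
\end{corollary}

Section \ref{outline} sketches the argument, and Section \ref{review} collects facts about automorphic forms. Theorem \ref{main} is proved in Section \ref{proof}, apart from four lemmas which are proved in Section \ref{technical}. The corollaries are deduced in Section \ref{corollaries}.

\medskip
\noindent{\bf Notation.} We write $e(x)=e^{2\pi ix}$. The constant $\eps>0$ is arbitrarily small and may change from line to line. Implied constants may depend on $\pi,f,\varphi,\eps$. A quantity is negligible if it is $O_A(t^{-A})$ for every $A$. When an amplitude or a phase is said to be $O(\rho)$, we mean that \emph{it and each of its derivatives} are $O(\rho)$.

\section{Outline of the proof}\label{outline}

Take $N=t^3$. In place of the delta method we use a period. The automorphic distribution of $\pi$ lives on the three-dimensional flag variety, on which $\rm SL_2(\R)$ has an open orbit. The quantity $N^{-1/2}\mathscr S(N)$ is the pairing of this distribution with a cusp form of frequency $t$ in the representation generated by $f$. Pairings of this kind were studied by Miller--Schmid \cite{MS2} and Li--Liu--Su--Sun \cite{LLSS}.

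Cut $\rm SL_2(\Z)\bs SL_2(\R)$ into $s^4$ boxes of size $s^{-1}\times s^{-1}\times s^{-2}$, and expand each to unit size by an element of $\rm SL_3(\Z)$. This is an analogue of Jutila's Farey dissection. It produces $s^4$ functions $w_i$, of norm about $1$ and frequency $K=t/s$. The functions of frequency at most $K$ form a space of dimension about $K^3$. The Cauchy--Schwarz inequality, used as in Bernstein--Reznikov \cite{BR} (compare also Nelson \cite{Nel}), then gives
\[
N^{-1}|\mathscr S(N)|^2\ll K^3s^{-4}\sum_{i,j}|\langle w_i,w_j\rangle|.
\]
Each $w_i$ is determined by a function $F_i$ of one variable. For $i\ne j$ one typically has $\langle w_i,w_j\rangle=K^{-1}\langle U_{ij}F_i,F_j\rangle$, where $U_{ij}$ is a bounded Fourier integral operator. (A related nondegeneracy is used in \cite{Han}.) The result is $K^3(1+s^4/K)$, and $s=t^{1/5}$ gives the exponent $6/5$.

To go further, we observe that boxes within distance $1/s$ of each other share the same $F_i$, while their operators $U_{ij}$ differ. An equidistribution argument, in the spirit of Venkatesh \cite{Ven}, shows that the phases of these operators are well spread. However, the phases have size $K$, and we can locate them only to within $K^{1-\gamma}$ for a small $\gamma>0$. The main new point, Lemma \ref{average}, is that this crude information already forces $\langle U_{ij}F,F'\rangle$ to be small on average. To prove it we raise the averaged operator to a high power, and difference the resulting phase until only its coarse part remains. This step is inspired by the multilinear exponential sums of Bourgain \cite{Bou} and their use by Bourgain--Dyatlov \cite{BD}, but no sum-product theorem is needed.

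\section{A review of automorphic forms}\label{review}

We use principal series models; see \cite{MS1} and \cite[Chapter 6]{Gol}. The Jacquet integrals below converge absolutely when the parameters $\nu,\mu_1,\mu_2$ have negative real parts, and they are entire in these parameters \cite[Chapter 15]{Wal}.

\subsection{Hecke cusp forms for $\rm GL_2$}
Let $H={\rm SL}_2(\R)$ and $\Gamma_H={\rm SL}_2(\Z)$. Put $\nu=(k_f-1)/2$ if $f$ is holomorphic of weight $k_f$, and take $\nu\in i\R$ if $f$ is a Maass form of eigenvalue $1/4-\nu^2$. Let $I_\nu$ be the space of smooth even functions on $\R^2\smallsetminus\{0\}$ that are homogeneous of degree $2\nu-1$, with the action $(xu)(\mathbf z)=u(x^{-1}\mathbf z)$. We write $u(z)=u(z,1)$. The functional
\begin{equation}\label{Lf}
\Lambda_f(u)=\sum_{n\ne0}\epsilon_n\lambda_f(|n|)|n|^\nu\int_\R u(z)e(nz)\dd z
\end{equation}
is continuous and $\Gamma_H$-invariant. Here $\epsilon_n=1$ for $n>0$, and for $n<0$ it is $0$ or the parity of $f$, according as $f$ is holomorphic or not. The functions $f_u(x)=\Lambda_f(xu)$ are smooth cusp forms. Computing the norm in the Kirillov model gives
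\begin{equation}\label{norm2}
\|f_u\|_2^2\ll\int_\R|\widehat u(\xi)|^2|\xi|^{2\Re\nu}\dd\xi\qquad(u\in C_c^\infty(\R)).
\end{equation}

\subsection{Hecke--Maass cusp forms for $\rm GL_3$}
Let $G={\rm SL}_3(\R)$ and $\Gamma={\rm SL}_3(\Z)$, and embed $H$ in the upper left corner. Let $B\subset G$ be the lower triangular subgroup, and put
\[
\n(\theta)=\begin{pmatrix}1&\theta_1&\theta_3\\&1&\theta_2\\&&1\end{pmatrix},\qquad
\chi(b)=|b_{11}|^{1-\mu_2}|b_{33}|^{\mu_1-1}\quad(b\in B).
\]
We use $\theta\in\R^3$ as a coordinate on $G/B$, and define $g\theta$ by $g\,\n(\theta)B=\n(g\theta)B$. Let $I_\mu$ be the space of smooth functions on $G$ with $w(gb)=\chi(b)w(g)$, on which $G$ acts by left translation.

The archimedean component of $\pi$ is spherical, generic and unitary. It is therefore isomorphic to some $I_\mu$ with $\Re\mu_1=\Re\mu_2=\sigma\in[0,1/2)$. The smooth cusp forms in $\pi$ are $\phi_w(g)=\Lambda_\pi(gw)$, where $\Lambda_\pi$ is the $\Gamma$-invariant functional
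\begin{equation}\label{Lpi}
\Lambda_\pi(w)=\sum_{h\in\mathsf U(\Z)\bs\Gamma_H}\ \sum_{r\ge1,\ n\ne0}\lambda_\pi(|n|,r)|n|^{\frac{\mu_1+2\mu_2}3}r^{\frac{2\mu_1+\mu_2}3}\int_{\R^3}(hw)(\n(\theta))e(n\theta_1+r\theta_2)\dd\theta .
\end{equation}
Here $\mathsf U\subset{\rm SL}_2$ is the upper unipotent subgroup. This is the usual Fourier--Whittaker expansion, with the matrix $\diag(|n|r,r,1)$ removed by a change of variables.

If $w$ has $\rm SO(3)$-type of dimension $2\ell+1$, then
\begin{equation}\label{norm3}
\|\phi_w\|_2\ll(1+\ell)^{2\sigma}\|w\|_{L^2({\rm SO}(3))}.
\end{equation}
For $\sigma=0$ the two norms are proportional. For $\sigma>0$ the invariant Hermitian form is given by the long intertwining operator. This is a product of three rank one operators, whose parameters $\mu$ have $|\Re\mu|=\sigma,2\sigma,\sigma$. Each acts on the vectors of weight $m$ for a copy of $\rm SO(2)$ by the scalar $\prod_{i\le|m|/2}\frac{2i-1+\mu}{2i-1-\mu}\ll(1+\ell)^{|\Re\mu|}$, up to sign. This proves \eqref{norm3}.

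\subsection{The mass in the cusp}
For $g\in{\rm SL}_d(\R)$ let $\hgt(g)=\max_{0\ne\mathbf m\in\Z^d}|\mathbf mg|^{-d}$, so that $\hgt(g)\gg1$. For $d=2$, the set where $\hgt>T$ has measure $O(1/T)$.

\begin{lemma}\label{cusp}
For $\phi=f_u$ or $\phi=\phi_w$ we have $\int|\phi|^2\hgt\ll\|\phi\|_2^{2-2\eps}\|\phi\cdot\hgt\|_\infty^{2\eps}$.
\end{lemma}

\begin{proof}
Let $\mathcal E(g,z)=\sum|\mathbf mg|^{-dz}$, summed over primitive $\mathbf m$. Rankin--Selberg unfolding gives $\int|\phi|^2\mathcal E(\cdot,z)=D(z)Z(z)$ for $z>1$. Here $D$ is a fixed Dirichlet series with a simple pole at $1$, and $Z(z)$ is the Mellin transform of a nonnegative function. Taking residues gives $Z(1)\ll\|\phi\|_2^2$. Since $\mathcal E(g,2)\ll\hgt(g)^2$, we have $Z(2)\ll\|\phi\cdot\hgt\|_\infty^2$. Finally $\hgt(g)\ll\mathcal E(g,1+\eps)$, and $Z(1+\eps)\le Z(1)^{1-\eps}Z(2)^\eps$ by H\"older's inequality.
\end{proof}

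By the rapid decay of cusp forms, $\|\phi\cdot\hgt\|_\infty$ is bounded by a fixed $C^k$-norm of $u$ or $w$. It will always be $t^{O(1)}$ below.

\section{Proof of the main theorem}\label{proof}

Let $t$ be large and $t^{1/5}\le s\le t^{1/4}$. Put
\[
K=t/s,\quad R=(t^3/N)^{1/2},\quad\kappa=R^{2/3},\quad X=s\kappa,\quad Y=s/\kappa,\quad M=1+\kappa^{-3}=1+N/t^3 .
\]
We shall find $\delta_0=\delta_0(\varphi)\in(0,1/4)$ such that
\begin{equation}\label{goal}
|\mathscr S(N)|^2\ll t^\eps MNK^3\big(1+t^{-\delta_0}s^4/K\big).
\end{equation}
Theorem \ref{main} then follows on taking $s=t^{(1+\delta_0)/5}$.

The Cauchy--Schwarz inequality and the Rankin--Selberg bounds give $\mathscr S(N)\ll N$. We may therefore assume $N\ge K^3$, that is, $Y\ge1$. Note also that $X\ge t^{2/15}$.

The Mellin transform of $V$ at $i\tau$ is $O((1+|\tau|)^{-1})$, and the range $|\tau|>t^{3/4}$ is negligible. At the cost of a factor $\log t$, we may thus assume that $V$ is a \emph{fixed} function supported in a short interval, provided we allow $\varphi(y)$ to be changed by $\tau'\log y$ with $|\tau'|\le t^{-1/4}$.

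\subsection{Writing the sum as a period}
Put $\alpha=\beta/(1-3\beta)$, with $\alpha=0$ in the logarithmic case. Then $1+3\alpha\ne0$, and \eqref{betacond} says that
\begin{equation}\label{alphacond}
3\alpha^2<2 .
\end{equation}
Let $T(y)=y\varphi'(y)$. The map $z(y)=-y/T(y)^3$ is a diffeomorphism near the support of $V$. Define $\psi$ by $\psi(z(y))=\varphi(y)-3T(y)$. Differentiating, we find a constant $c'\ne0$ with
\begin{equation}\label{psi}
z\psi'(z)=T(y)=c'|z|^\alpha+O(t^{-1/4}).
\end{equation}

The group $H$ acts freely on the orbit of $\n(0,0,R)B$, which is open in $G/B$. We identify this orbit with $H$. For $u\in C_c^\infty(\R^\times)$ set
\[
\Xi\big(x\,\n(0,0,R)\,b\big)=f_u(x)\chi(b)\qquad(x\in H,\ b\in B).
\]
If $W_0\in C_c^\infty(H)$, then $W_0\Xi\in I_\mu$. The left side of
\begin{equation}\label{period}
\int_{\Gamma_H\bs H}\Lambda_\pi\big((xW_0)\,\Xi\big)\dd x=\mathcal P(u)\int_HW_0
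\end{equation}
is a left-invariant distribution in $W_0$. Hence \eqref{period} defines a number $\mathcal P(u)$.

\begin{lemma}\label{lemperiod}
There is an amplitude $U=O(1)$, supported in $z(\operatorname{supp}V)$, such that $u=Ue(t\psi)$ satisfies
\[
|\mathscr S(N)|\ll N^{1/2}R^{\sigma-1}t^{-2\sigma-\Re\nu}|\mathcal P(u)|+1 .
\]
\end{lemma}

\begin{proof}
Take $\int W_0=1$, and write $\n(\theta)=x_\theta\,\n(0,0,R)\,b_\theta$. We insert \eqref{Lpi} and \eqref{Lf} into \eqref{period} and unfold. Up to a constant depending on the choice of Haar measures,
\begin{gather*}
\mathcal P(u)=\sum_{r\ge1,\ n\ne0}\epsilon_n\lambda_\pi(|n|,r)\lambda_f(|n|)|n|^{\nu+\frac{\mu_1+2\mu_2}3}r^{\frac{2\mu_1+\mu_2}3}\mathcal J(n,r),\\
\mathcal J(n,r)=\int_{\mathsf U(\R)\bs H}\iint W_0(x^{-1}x_\theta)\chi(b_\theta)(x_\theta u)(z)\,e(nz-n\theta_1+r\theta_2)\dd z\dd\theta\dd x .
\end{gather*}
The inner integrals are Jacquet integrals. The outer integral and the sum converge absolutely, by the decay of Whittaker functions.

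Formally, the integrals over $x$ and $\theta_1$ combine to give $\int W_0=1$, and we are left with $\theta_1=0$. There we have $x_\theta=\left(\begin{smallmatrix}\theta_3/R&0\\\theta_2/R&R/\theta_3\end{smallmatrix}\right)$ and $b_\theta=x_\theta^{-1}$. The substitution $(\theta_2,\theta_3,z)=(y_1+y_2,y_1y_3,y_3)$ gives
\begin{equation}\label{hankel}
\mathcal J(n,r)=R^{2-\mu_2-2\nu}\int_{\R^3}u\Big(\frac{-R^2}{y_1y_2y_3}\Big)e(ry_1+ry_2+ny_3)\dd\mathfrak m,
\end{equation}
where $\mathrm d\mathfrak m=|y_1|^{\mu_2-1}|y_2|^{2\nu-1}|y_3|^{\mu_2+2\nu-1}\dd y_1\dd y_2\dd y_3$. The integral is understood as a sum over a smooth dyadic partition. Integration by parts in the largest $|y_i|$ shows that this sum converges rapidly, locally uniformly in $\mu_2$ and $\nu$.

To justify \eqref{hankel}, insert in the $x$-integral a cutoff, with bounded logarithmic derivatives, that restricts the norm of the bottom row of $x$ to $[1/Q,Q]$. When $\mu_1,\mu_2,\nu$ have negative real parts, Fubini's theorem applies. It gives \eqref{hankel} with an extra smooth cutoff in the bottom row of $x_\theta$. On the support of $u$ this row has norm $\asymp(|y_1|+|y_2|)/R$, so the extra cutoff has bounded logarithmic derivatives in the $y_i$. The dyadic sum therefore converges uniformly in $Q$. We continue analytically in the parameters and let $Q\to\infty$.

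Rescaling the $y_i$, we obtain
\begin{gather*}
\mathcal P(u)=R^{2-\mu_2-2\nu}t^{2\mu_2+4\nu}\sum_{r\ge1,\ n\ne0}\epsilon_n\lambda_\pi(|n|,r)\lambda_f(|n|)|r^2n|^{\frac{\mu_1-\mu_2}3-\nu}\,\mathcal W(r^2n/N),\\
\mathcal W(y)=\int U(z)\,e\big(t(\psi(z)+y_1+y_2+y_3)\big)\dd\mathfrak m,\qquad z=-y/(y_1y_2y_3).
\end{gather*}
By \eqref{psi}, a stationary point must satisfy $y_1=y_2=y_3=T(y)$ and $z=z(y)$. Integration by parts shows that the terms with $y$ outside a small neighbourhood of $\operatorname{supp}V$ are negligible in total. At the stationary point the phase equals $t\varphi(y)$. Its Hessian in the variables $\log|y_i|$ has determinant $(tT(y))^3(1+3\alpha+o(1))$. By stationary phase,
\[
\mathcal W(y)\sim t^{-3/2}e(t\varphi(y))\sum_{i\ge0}t^{-i}(\mathscr D_iU)(z(y)),
\]
where the $\mathscr D_i$ are differential operators and $\mathscr D_0$ is multiplication by a function of size $\asymp1$. Solving recursively for $U=\sum t^{-i}U_i$, we can make the last sum equal to $y^{\nu-(\mu_1-\mu_2)/3}V(y)+O(t^{-10})$. Then $\mathcal P(u)$ is $\mathscr S(N)+O(1)$ times a factor of modulus
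\[
R^{2-\sigma-2\Re\nu}\,t^{2\sigma+4\Re\nu-3/2}N^{-\Re\nu}=R^{1-\sigma}t^{2\sigma+\Re\nu}N^{-1/2}.\qedhere
\]
\end{proof}

\subsection{Applying the Cauchy--Schwarz inequality}
Let
\[
g_s=\n(0,0,R)\diag\big(R^{1/3}/s,\ R^{1/3},\ sR^{-2/3}\big).
\]
On the diagonal factor, $|\chi|$ equals $(s^2/R)^{\sigma-1}$. Matrix multiplication gives $g_s\n(\theta)=h_s(\theta)g_sb_s(\theta)$, where, with $D=1+(\theta_3-\theta_1\theta_2)/s^2$,
\begin{equation}\label{hs}
h_s(\theta)=\begin{pmatrix}1+\theta_3/s^2&\theta_1/(sD)\\\theta_2/s&1/D\end{pmatrix},\qquad
b_s(\theta)=\begin{pmatrix}1/D&&\\-\theta_2/s^2&D&\\&&1\end{pmatrix}.
\end{equation}
In particular, in the coordinates $g=xg_sb$ with $x\in H$ and $b$ in a compact subset of $B$, Haar measure is
\begin{equation}\label{haar}
\mathrm dg\asymp s^4\dd x\dd b ,
\end{equation}
with a density independent of $x$. These formulas hold for every $s\ge1$.

Fix a small compact neighbourhood $\Omega$ of the identity in $B$, and a bump function $W\ge0$ supported near $\theta=0$. Put $\mathcal D=Hg_s\Omega$. For $g\in\mathcal D$ define $w_g\in I_\mu$ by $w_g(\n(\theta))=W(\theta)\Xi(g\n(\theta))$. If $g=xg_sb$, then $gw_g=(xW_b)\Xi$, where $W_b(h_s(b\theta))=W(\theta)$. Since $\int_HW_b\asymp s^{-4}$, it follows from \eqref{period} and \eqref{haar} that
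\[
|\mathcal P(u)|\asymp\Big|\int_{\Gamma_H\bs\mathcal D}\phi_{w_g}(g)\dd g\Big| .
\]
The derivatives of $w_g$ of order $j$ are $O(K^jt^C)$, with $C$ independent of $j$. So the $\rm SO(3)$-types with $\ell>Kt^\eps$ are negligible. Let $\{e_i\}$ be an $L^2({\rm SO}(3))$-orthonormal basis of the remaining types. By \eqref{norm3} and Lemma \ref{cusp},
\[
\int_{\Gamma\bs G}\sum_i|\phi_{e_i}(g)|^2\hgt(g)\dd g\ll t^\eps K^{3+4\sigma}.
\]
We expand $w_g$ in this basis, fold the integral to $\Gamma\bs G$, and apply the Cauchy--Schwarz inequality in $(i,g)$. Together with Lemma \ref{lemperiod}, this gives
\begin{equation}\label{cauchy}
|\mathscr S(N)|^2\ll t^\eps NK^3\,\mathbf\Sigma+1,\qquad
\mathbf\Sigma=\frac1{s^4}\int_{\Gamma\bs G}\sum_{g_1,g_2}|\mathcal I(g_1,g_2)|\frac{\mathrm dg}{\hgt(g)} .
\end{equation}
Here $g_1,g_2$ run over $\Gamma_H\bs(\Gamma g\cap\mathcal D)$, and
\[
\mathcal I(g_1,g_2)=(s^2/R)^{2-2\sigma}t^{-2\Re\nu}\int W(\theta)^2\,\Xi(g_1\n(\theta))\overline{\Xi(g_2\n(\theta))}\dd\theta .
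\]

\subsection{The correlations as bilinear forms}\label{bilinear}
Write $z=z_0e^v$ with $z_0$ fixed, so that $|v|\le1/4$ on the support of $U$. For bounded $\theta_1,\theta_2$ and $|\theta_3|\le s$, formulas \eqref{psi} and \eqref{hs} give
\[
\omega_s(\theta,v):=s\big(\psi(h_s(\theta)^{-1}z)-\psi(z)\big)=\omega(\theta,v)+O\big((1+|\theta_3|)/s\big).
\]
The main term comes from $-\psi'(z)\theta_1+z^2\psi'(z)\theta_2$. Explicitly, with constants $c_1,c_2\ne0$,
\[
\omega(\theta,v)=\xi_1(v)\theta_1+\xi_2(v)\theta_2,\qquad\xi_1(v)=c_1e^{(\alpha-1)v},\quad\xi_2(v)=c_2e^{(\alpha+1)v}.
\]

Let $U_*\in C_c^\infty(-1/2,1/2)$ equal $1$ on $[-1/3,1/3]$, and put $u_m=U_*(v)e(mv+t\psi(z))$. For $|v|\le1/2$ define
\[
F_x(v)=t^{-\Re\nu}\sum_{|m|\le Kt^\eps}f_{u_m}(x)e(-mv),\qquad E(x)=\|F_x\|_2+t^{-10}\hgt(x)^{-1}.
\]
Applying Lemma \ref{cusp} to translates of the $f_{u_m}$ and using \eqref{norm2}, we get
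\begin{equation}\label{Ebound}
\int_{\Gamma_H\bs H}E(x)^2\hgt(xh)\dd x\ll t^\eps K\qquad(h\in H,\ \|h\|\le t).
\end{equation}
The function $h_s(\theta)u$ is the product of $e(t\psi)$ and $A\,e(K\omega_s(\theta,v))$, for an amplitude $A=O(1)$. Expanding the second factor in a Fourier series in $v$ gives
\[
t^{-\Re\nu}f_u(xh_s(\theta))=\int F_x(v)A(\theta,v)e(K\omega_s(\theta,v))\dd v+O(t^{-100}E(x)).
\]

Now let $1\le J\le t^{1/10}$, and consider two points
\begin{equation}\label{points}
g_1=x_1g_s\n(\vartheta)b_1,\qquad g_2=x_2g_s\n(\vartheta')b_2,\qquad\vartheta,\vartheta'\in[0,1]^2\times[0,J],
\end{equation}
with $b_1,b_2\in B$ near the identity. We always write $b=b_1b_2^{-1}$. After the substitution $\theta\mapsto b_2^{-1}\theta$, the integral $\mathcal I(g_1,g_2)$ becomes $\mathcal B(F_{x_1},F_{x_2})+O(t^{-99}E(x_1)E(x_2))$, where
\begin{equation}\label{form}
\mathcal B(F,F')=\iiint F(v)\overline{F'(v')}A(v,v',\theta)\,e\big(K\Phi(v,v',\theta)\big)\dd\theta\dd v\dd v'.
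\end{equation}
Here $A=O(1)$ and $\Phi=\omega_s(\n(\vartheta)b\theta,v)-\omega_s(\n(\vartheta')\theta,v')$. Thus
\begin{equation}\label{phase}
\Phi=\Phi_b+\omega(\vartheta,v)-\omega(\vartheta',v')+O(J/s),\qquad\Phi_b=\omega(b\theta,v)-\omega(\theta,v').
\end{equation}

Put $|b|_*=|b_{21}|+|b_{32}|+|b_{31}|^{1/2}$. Let $\mathcal Q$ be the compact set of $b\in B$ for which $|b|_*$ and the diagonal entries lie in $[1/2,2]$. In the next two lemmas, $b\in\mathcal Q$ and $A$ is a fixed amplitude whose support in $\theta$ is close to $0$.

\begin{lemma}\label{individual}
If $\Phi-\Phi_b$ is $O(1)$ and sufficiently small in $C^2$, then $\mathcal B(F,F')\ll K^{-2}\|F\|_2\|F'\|_2$.
\end{lemma}

\begin{lemma}\label{average}
For every $\gamma>0$ there is $\delta_1>0$ with the following property. Suppose that $|b_{31}(b^{-1})_{31}|\ge K^{-\delta_1}$. For $(a,a')\in[-1,1]^2$, let $\mathcal B_{a,a'}$ be the form \eqref{form} with phase
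\[
\Phi_b+a\,\xi_2(v)+a'\xi_2(v')+O(K^{-\gamma}),
\]
where the error term depends on $(a,a')$ measurably but otherwise arbitrarily. Then
\[
\iint|\mathcal B_{a,a'}(F,F')|\dd a\dd a'\ll K^{-2-\delta_1}\|F\|_2\|F'\|_2 .
\]
\end{lemma}

To apply these lemmas when $|b|_*$ is about $\lambda\in[C/s,1]$, with $C$ a large constant, we \emph{rescale}. Conjugation by $\diag(\lambda,1,\lambda^{-1})$ moves $b$ into $\mathcal Q$ and takes $\theta$ to $\theta^\lambda=(\lambda\theta_1,\lambda\theta_2,\lambda^2\theta_3)$. Moreover $h_s(\theta)=h_{\lambda s}(\theta^\lambda)$. Hence $\mathcal B$ is $\lambda^{-4}$ times a form of the same kind, with $K,s,\vartheta,\vartheta'$ replaced by $K/\lambda,\lambda s,\vartheta^\lambda,\vartheta'^\lambda$.

The Fourier transform of the rescaled amplitude has a majorant that depends only on $\lambda$, has integral $O(1)$, and is negligible at frequencies beyond $t^\eps\lambda^{-2}$. Fourier inversion therefore reduces us to a fixed amplitude. Each frequency changes the phase by $O(t^\eps/(\lambda K))=O(1/(\lambda s))$, which is harmless.

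We now take $\vartheta=\vartheta'=0$, so that $g_i=x_ig_sb_i$. Write $\q(g)$ for the bottom row of $g$. We claim that
\begin{equation}\label{three}
\frac{\mathcal I(g_1,g_2)}{E(x_1)E(x_2)}\ll
\begin{cases}
K^{-1}&\text{always},\\
K^{-2}|b|_*^{-2}&\text{if }|b|_*\ge C/s,\\
t^{-99}&\text{if }\q(g_1)=\pm\q(g_2)\text{ and }\|b-I\|\ge t^\eps/K.
\end{cases}
\end{equation}
The first bound follows from the Cauchy--Schwarz inequality in $\theta$ and Lemma \ref{hormander} with $d=0$, because $\partial_{\theta_1}\partial_v\omega_s\asymp1$. The second follows from Lemma \ref{individual} after rescaling.

In the third case, $b=\left(\begin{smallmatrix}d&0\\m&1/d\end{smallmatrix}\right)\in H$ and
\[
\nabla_\theta\Phi_b=\Big(\frac{\xi_1(v)}{(m\theta_1+1/d)^2}-\xi_1(v'),\ \ \frac{\xi_2(v)}d-\xi_2(v'),\ \ m\,\xi_2(v)\Big).
\]
The norm of this vector controls $m$, $(\alpha-1)(v-v')+2\log d$ and $(\alpha+1)(v-v')-\log d$. Since $1+3\alpha\ne0$, it is $\gg\Delta:=\|b-I\|+|v-v'|$. As functions of $\theta$, we have $\Phi=O(\Delta)$ and $\Phi-\Phi_b=O(\Delta/s)$. Repeated integration by parts completes the proof of \eqref{three}.

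\subsection{The non-generic pairs}
We need the following counting lemma. Points of $G$ are counted modulo $\Gamma_H$.

\begin{lemma}\label{counting}
For each $1\le s'\le s$ there are $h_\pm\in H$ of norm at most $t$ such that the following hold, with $\mathfrak h_{s'}(x)=\hgt(xh_+)+\hgt(xh_-)$.

(1) Let $\mathcal O\subset B$ be a fixed compact set. The number of $g_1\in\Gamma xg_{s'}\cap Hg_{s'}\mathcal O$ is
\[
\ll t^\eps s'^4\,\mathfrak h_{s'}(x)\big(1+(s'\kappa)^{-3}+(s'/\kappa)^{-3}\big).
\]
The last term may be dropped if the $g_1$ with $\q(g_1)=\pm\q(xg_{s'})$ are omitted.

(2) Given $g_2$ in \eqref{cauchy}, there are $O(\mathfrak h_s(x_2))$ points $g_1$ with $\q(g_1)=\pm\q(g_2)$ and $\|b-I\|\le t^\eps/K$.

(3) Let $\hgt(g)\le\hh$ and $s^{-1/2}\le\eta\le1$. Given $g_1$ in \eqref{cauchy}, there are $O(t^\eps\hh^{O(1)}M\eta s^4)$ points $g_2$ with $\q(g_2)\ne\pm\q(g_1)$ and $|b_{31}|\le\eta$.
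\end{lemma}

Consider first the pairs with $|b|_*\le\lambda_0$ or $\q(g_1)=\pm\q(g_2)$. We use $E(x_1)E(x_2)\le E(x_1)^2+E(x_2)^2$. The two terms are treated alike, since $|b^{-1}|_*\asymp|b|_*$. Fix $g_2$, and note that $g_s=g_{\lambda s}\diag(\lambda,1,\lambda^{-1})$. For $\lambda\ge1/s$, part (1) with $s'=\lambda s$ shows that there are $O(t^\eps M(\lambda s)^4\mathfrak h_{\lambda s}(x_2))$ points $g_1$ with $|b|_*\ll\lambda$ and $\q(g_1)\ne\pm\q(g_2)$. The remaining $g_1$ are handled by part (2) and the last case of \eqref{three}.

We unfold the sum over $g_2$ and apply \eqref{haar}, \eqref{Ebound} and \eqref{three}. The contribution of these pairs to $\mathbf\Sigma$ is
\begin{equation}\label{near}
\ll t^\eps MK\Big(K^{-1}+\sum_{\lambda\le\lambda_0\ \rm dyadic}K^{-2}\lambda^{-2}(\lambda s)^4\Big)\ll t^\eps M\big(1+\lambda_0^2s^4/K\big).
\end{equation}
With $\lambda_0=1$ this covers all pairs and already gives the exponent $6/5+\eps$.

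Let $\hh$ and $\eta^{-1}$ be small powers of $t$, to be chosen later. The weight $1/\hgt(g)$ was not used in proving \eqref{near}. So the region $\hgt(g)>\hh$ contributes $O(t^\eps M(1+\hh^{-1}s^4/K))$, and from now on we assume $\hgt(g)\le\hh$.

Call a pair \emph{generic} if $|b_{31}|>\eta$ and $|(b^{-1})_{31}|>\eta$. Take $\lambda_0=\eta^{1/8}$, and consider the non-generic pairs not covered by \eqref{near}. By symmetry we may suppose that $|b_{31}|\le\eta$. Then
\[
\mathcal I(g_1,g_2)\ll K^{-2}\eta^{-1/4}\big(\eta^{-1/2}E(x_1)^2+\eta^{1/2}E(x_2)^2\big).
\]
We sum the first term by part (3) of Lemma \ref{counting}, and the second by part (1). Altogether,
\begin{equation}\label{nongeneric}
\mathbf\Sigma\ll t^\eps M\Big(1+\big(\hh^{-1}+\hh^{O(1)}\eta^{1/4}\big)\frac{s^4}K\Big)+\mathbf\Sigma_{\rm gen},
\end{equation}
where $\mathbf\Sigma_{\rm gen}$ is the contribution of the generic pairs with $\hgt(g)\le\hh$.

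\subsection{The generic pairs}
Let $\Omega'\subset B$ be a slightly larger neighbourhood than $\Omega$. Cut the seven-dimensional set $[0,1]^2\times\Omega'$ into cubes $\mathcal C$ of side $\rho$. A \emph{column} is a set of $1/\rho$ cubes that differ only in their second coordinate. For fixed $g$, let $n_{\mathcal C}(x)$ be the number of $(\vartheta,b_1)$ with
\[
(\vartheta_1,\vartheta_2,b_1)\in\mathcal C,\qquad0\le\vartheta_3\le J,\qquad xg_s\n(\vartheta)b_1\in\Gamma g .
\]

\begin{lemma}\label{spread}
There is an absolute constant $0<\gamma_0\le1/300$ such that the following holds for $\rho\asymp t^{-\gamma_0}$ and a suitable $1\le J\le t^{1/10}$. If $\hgt(g)\le\hh\le1/\rho$, then $n_{\mathcal C}\le m_{\mathcal C}+r_{\mathcal C}$, where $m_{\mathcal C},r_{\mathcal C}\ge0$, the function $m_{\mathcal C}$ depends only on the column of $\mathcal C$, and
\[
\sum_{\mathcal C}m_{\mathcal C}(x)\ll\hh^{O(1)}J,\qquad\|r_{\mathcal C}\|_{L^2(\Gamma_H\bs H)}\ll\rho^8J .
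\]
\end{lemma}

Assume $\eta\ge\rho^{1/2}$. By \eqref{hs}, a point $x'g_sb'\in\mathcal D$ equals $xg_s\n(\vartheta)b_1$, where $x=x'h_s(\vartheta)^{-1}$ and $b_1=b'+O(J/s^2)$. As $\vartheta$ runs over $[0,1]^2\times[0,J]$, the point $x$ sweeps out a set of measure $\asymp Js^{-4}$. We average over these representations of $g_1$ and $g_2$. For each $g$ this gives
\begin{equation}\label{tubes}
\sum_{g_1,g_2\ \rm generic}|\mathcal I(g_1,g_2)|\ll\frac{s^8}{J^2}\iint_{(\Gamma_H\bs H)^2}\sum_{\mathcal C,\mathcal C'}n_{\mathcal C}(x_1)n_{\mathcal C'}(x_2)\,\mathcal I^*_{\mathcal C,\mathcal C'}(x_1,x_2)\dd x_1\dd x_2 .
\end{equation}
Here $\mathcal I^*_{\mathcal C,\mathcal C'}$ is the supremum of $|\mathcal I|$ over the points \eqref{points} with parameters in $\mathcal C$ and $\mathcal C'$. The sum is restricted to pairs of columns on which $|b_{31}|,|(b^{-1})_{31}|\ge\eta/2$.

Fix $x_1,x_2$ and such a pair of columns. Then $\vartheta_1,\vartheta_1'$ and $b$ are constant up to $O(\rho)$, and $|b|_*\asymp\lambda\gg\eta^{1/2}$. We rescale as in Section \ref{bilinear}, and absorb the fixed multiples of $\xi_1(v)$ and $\xi_1(v')$ in \eqref{phase} into $F_{x_1}$ and $F_{x_2}$. The phase becomes
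\[
\Phi_{b_0}+\lambda\vartheta_2\,\xi_2(v)-\lambda\vartheta_2'\,\xi_2(v')+O(\rho^{1/2}),
\]
for a fixed $b_0\in\mathcal Q$ with $|(b_0)_{31}(b_0^{-1})_{31}|\ge\eta^2/4$. Lemma \ref{individual} gives
\begin{equation}\label{sup1}
\mathcal I^*_{\mathcal C,\mathcal C'}\ll\eta^{-1}K^{-2}E(x_1)E(x_2).
\end{equation}

Next, choose in each pair of cubes a point where $|\mathcal I|\ge\frac12\mathcal I^*_{\mathcal C,\mathcal C'}$. Attach its phase to every $(a,a')=(\lambda\vartheta_2,-\lambda\vartheta_2')$ arising from that pair of cubes. The resulting family satisfies the hypothesis of Lemma \ref{average} with $\gamma=\gamma_0/2$. Provided that $\eta^2\ge4K^{-\delta_1}$, we obtain
\begin{equation}\label{sup2}
\rho^2\sum_{\mathcal C,\mathcal C'}\mathcal I^*_{\mathcal C,\mathcal C'}\ll\eta^{-O(1)}K^{-2-\delta_1}E(x_1)E(x_2),
\end{equation}
where the sum is over the two columns.

Now insert Lemma \ref{spread} into \eqref{tubes}. We use \eqref{sup2} for the terms $m_{\mathcal C}m_{\mathcal C'}$ and \eqref{sup1} for the others. We have $\|E\|_2^2\ll t^\eps K$ and $\sum_{\mathcal C}\|r_{\mathcal C}\|_2\ll\rho J$. The Cauchy--Schwarz inequality in $x_1$ and $x_2$ therefore gives
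\begin{equation}\label{generic}
\mathbf\Sigma_{\rm gen}\ll t^\eps(\hh/\eta)^{O(1)}\big(K^{-\delta_1}+\rho\big)s^4/K .
\end{equation}

\subsection{Completion of the proof}
The exponents $O(1)$ in \eqref{nongeneric} and \eqref{generic} are absolute, and $\gamma_0,\delta_1$ do not depend on $\eta$ or $\hh$. Take $\eta=t^{-\delta_2}$ with $\delta_2$ small in terms of $\gamma_0$ and $\delta_1$. Then take $\hh=t^{\delta_0}$ with $\delta_0$ small in terms of $\delta_2$. We get
\[
\mathbf\Sigma\ll t^\eps M\big(1+t^{-\delta_0}s^4/K\big).
\]
By \eqref{cauchy}, this proves \eqref{goal} and hence Theorem \ref{main}.

\section{Proofs of Lemmas \ref{individual}--\ref{spread}}\label{technical}

\subsection{Proof of Lemma \ref{individual}}
By Lemma \ref{hormander} and compactness, it suffices to show that $\det\partial_{(v,\theta)}\partial_{(v',\theta)}\Phi_b\ne0$ at every point $(v,v',\theta)$ where $\nabla_\theta\Phi_b=0$.

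Let $\mathbf t_v\in G$ be the diagonal matrix that multiplies $\theta_1$ by $\xi_1(v)$ and $\theta_2$ by $\xi_2(v)$. At the given point, define $b^*\in B$ by
\begin{equation}\label{bstar}
b=\n(b\theta)\,\mathbf t_v^{-1}\,b^*\,\mathbf t_{v'}\,\n(\theta)^{-1}.
\end{equation}
We change variables on $G/B$ by $\n(\theta)\mathbf t_{v'}^{-1}$, translate $v$ and $v'$, and discard functions of $v$ alone or $v'$ alone. This reduces us to $b=b^*$, $c_1=c_2=1$, and the point $(0,0,0)$.

A unipotent $b^*$ with entries $b^*_{21}=m_1$, $b^*_{32}=m_2$, $b^*_{31}=m_+$ acts by
\begin{equation}\label{action}
(b^*\theta)_1=\frac{\theta_1+m_2(\theta_1\theta_2-\theta_3)}{1+m_1\theta_1+m_-(\theta_1\theta_2-\theta_3)},\qquad
(b^*\theta)_2=\frac{\theta_2+m_1\theta_3}{1+m_2\theta_2+m_+\theta_3},
\end{equation}
where $m_-=m_1m_2-m_+$ is the $(3,1)$ entry of the inverse. A diagonal factor on the left multiplies these two expressions by constants. Comparing linear terms, we see that the origin is critical only if $b^*$ is unipotent and $m_1=m_2=m$, say. Write $m_\pm=m^2/2\pm l$. If $m=l=0$, then \eqref{bstar} makes $b$ upper triangular, which is impossible for $b\in\mathcal Q$.

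Expanding \eqref{action} to second order gives
\[
\partial_{(v,\theta)}\partial_{(v',\theta)}\Phi_{b^*}=
\begin{pmatrix}
0&\alpha-1&\alpha+1&2m\\
1-\alpha&-2m&m&\frac32m^2-l\\
-1-\alpha&m&-2m&-\frac32m^2-l\\
0&\frac32m^2-l&-\frac32m^2-l&-2m^3
\end{pmatrix}.
\]
Its determinant is
\begin{equation}\label{det}
(3\alpha^2-2)m^4-4l^2 ,
\end{equation}
which is negative by \eqref{alphacond}.\qed

\subsection{Proof of Lemma \ref{average}}
By compactness and a partition of unity, we may assume that $b$ lies near a fixed element of $\mathcal Q$. We may also assume that $A$ is supported in a small ball around a point where $\nabla_\theta\Phi_b$ vanishes for that element, since the other pieces are negligible. By \eqref{det}, on a larger ball the two maps
\begin{equation}\label{diffeos}
(v,\theta)\mapsto(\partial_{v'}\Phi_b,\nabla_\theta\Phi_b),\qquad(v',\theta)\mapsto(-\partial_v\Phi_b,\nabla_\theta\Phi_b)
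\end{equation}
are analytic diffeomorphisms onto their images, the remaining variable being fixed. Let $\mathcal V(v,\zeta)$ be the $v'$-coordinate of the preimage of $(\zeta,0)$ under the second map. Put
\[
D_j(b,v,\zeta)=\partial_\zeta^j\,\xi_2(\mathcal V(v,\zeta)).
\]

\emph{Step 1: some high derivative $D_j$ is not small.}
Suppose that $b_{31}(b^{-1})_{31}\ne0$, and fix $b$ and $v$. We claim that $\xi_2(\mathcal V(v,\zeta))$ is not a polynomial in $\zeta$.

Compare the first columns of the two sides of \eqref{bstar}, and the last rows of their inverses. With constants $C_\pm\ne0$ depending only on $b$ and $v$, this gives $m_\pm=C_\pm e^{(\pm1/3-\alpha)v'}$ and
\[
\frac{b_{21}}{b_{31}}=(b\theta)_2+\frac m{m_+\xi_2(v)},\qquad
-\frac{(b^{-1})_{32}}{(b^{-1})_{31}}=(b\theta)_1+\frac m{m_-\xi_1(v)} .
\]
Now $-\zeta=(\alpha-1)\xi_1(v)(b\theta)_1+(\alpha+1)\xi_2(v)(b\theta)_2$ and $m^2=m_++m_-$. Hence, for a constant $\zeta_0$,
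\begin{equation}\label{curve}
(\zeta-\zeta_0)^2=(m_++m_-)\Big(\frac{\alpha-1}{m_-}+\frac{\alpha+1}{m_+}\Big)^2 .
\end{equation}
In particular $v'$ is not constant in $\zeta$. If $e^{(\alpha+1)v'}$ were a polynomial in $\zeta$, we could continue \eqref{curve} analytically along a path tending to one of its complex zeros. Along this path $\Re v'\to-\infty$. The right side of \eqref{curve} is then asymptotic to a nonzero multiple of $e^{(\alpha-1)v'}$, which is unbounded because $|\alpha|<1$. The left side stays bounded. This proves the claim.

Let $j_0=\lceil2/\gamma\rceil$. By the claim, the common zeros of the $D_j$ with $j\ge j_0$ lie in the set $b_{31}(b^{-1})_{31}=0$. All the $D_j$ are holomorphic in one complex neighbourhood of our compact set of $(b,v,\zeta)$. By the Noetherian property, finitely many of them, say those with $j_0\le j\le j_1$, have the same common zeros on that set. The \L ojasiewicz inequality \cite[Theorem 6.4]{BM} gives $\max_{j_0\le j\le j_1}|D_j|\gg|b_{31}(b^{-1})_{31}|^{C}$ for some $C$. Put
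\[
\varpi_j=K^{-1/(j+3/2)},\qquad\varpi=\varpi_{j_1}.
\]
Then $K^{-\gamma}\le\varpi_j^2$ and $\varpi_j\le\varpi$ for $j_0\le j\le j_1$. If $\delta_1$ is small enough,
\begin{equation}\label{Dj}
\max_{j_0\le j\le j_1}|D_j|\gg\varpi^{1/8}.
\end{equation}

\emph{Step 2: passing to a high power.}
Cover $[-1,1]^2$ by squares of side $\varpi$. Fixed multiples of $\xi_2(v)$ and $\xi_2(v')$ can be absorbed into $F$ and $F'$, so it suffices to bound the mean over $[0,\varpi]^2$. Write $\mathcal B_{a,a'}(F,F')=K^{-2}\langle U_{a,a'}F,F'\rangle$. We must show that $\|\mathsf X\|\ll K^{-\delta_1}$, where $\mathsf X=\E\,\varsigma(a,a')U_{a,a'}$ and $\varsigma$ is any measurable function of modulus $1$. Put
\[
L=2^{j_1+3}j_1(j_1+2),\qquad k=(j_1+1)L .
\]
Let $S(v_0,\zeta)$ be the value at $v_0$ of $(\mathsf X^*\mathsf X)^k$ applied to the function $e(K\zeta v)$. We shall prove that
\begin{equation}\label{symbol}
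S(v_0,\zeta)\ll K^{-1}(1+|\zeta|)^{-1}.
\end{equation}
By Plancherel's theorem, the squared Hilbert--Schmidt norm of $(\mathsf X^*\mathsf X)^k$ is then $K\iint|S|^2\ll K^{-1}$. This gives $\|\mathsf X\|\ll K^{-1/(4k)}$, as required.

\emph{Step 3: stationary phase.}
Expand the power. Then $S$ is a mean over $2k$ independent points of $[0,\varpi]^2$, with unimodular weights, of $K^{4k}$ times an integral in the $8k$ variables $v_i,v_i',\theta^{(i)},\theta'^{(i)}$. The phase is $K$ times
\[
\sum_{i=1}^k\Big[(\Phi_b+P_i)(v_i,v_i',\theta^{(i)})-(\Phi_b+Q_i)(v_{i-1},v_i',\theta'^{(i)})\Big]+\zeta v_k .
\]
Here $P_i=a_i\xi_2(v)+a_i'\xi_2(v')+O(K^{-\gamma})$, and the $Q_i$ have the same shape.

Suppose for a moment that $Q_i=0$ and $P_i=a_i\xi_2(v)$ for all $i$. By the first map in \eqref{diffeos}, the critical point equations in $v_i',\theta^{(i)},\theta'^{(i)}$ force $v_i=v_{i-1}$ and $\theta^{(i)}=\theta'^{(i)}$. By the second map, the equations in the $v_i$ then determine the critical point, and
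\begin{equation}\label{vi}
v_i'=\mathcal V\big(v_0,\ \zeta+\xi_2'(v_0)(a_i+\dots+a_k)\big).
\end{equation}
The same argument applied to the linearized equations shows that this critical point is nondegenerate. If there is no critical point near the support when all $a_i=0$, then \eqref{symbol} follows by integration by parts. So we assume that there is one, and let $(v_0,v_*',\theta_*)$ be the common value of the triples $(v_i,v_i',\theta^{(i)})$ there.

General $P_i,Q_i$ are $O(\varpi)$, so they move the critical point by $O(\varpi)$. Since $\varpi^{2j_1+3}=K^{-2}$, in the leading term of the stationary phase formula we may replace them by their Taylor polynomials of degree $2j_1+3$ at $(v_0,v_*',\theta_*)$. We keep the names $P_i,Q_i$ for these polynomials, which lie in a fixed finite-dimensional space. Thus
\[
P_i=a_i\mathsf e+a_i'\mathsf e'+O(K^{-\gamma}),
\]
where $\mathsf e$ and $\mathsf e'$ are the Taylor polynomials of $\xi_2(v)$ and $\xi_2(v')$. By Lemma \ref{stationary}, $K^{4k}$ times the integral equals
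\[
\mathcal A(\mathbf P,\mathbf Q)\,e\big(K\Theta(\mathbf P,\mathbf Q)\big)+O(K^{-1}).
\]
The critical value $\Theta$ and the amplitude $\mathcal A$ are smooth near $0$, with bounded derivatives.

The derivative of $\Theta$ with respect to $P_i$ in the direction $\mathsf e'$ is $\mathsf e'(v_i')$. Differentiate this in the direction $\mathsf e$ with respect to each of $P_{i_1},\dots,P_{i_j}$, where $j\le j_1$. By \eqref{vi}, the result at $\mathbf P=\mathbf Q=0$ is
\begin{equation}\label{mixed}
\xi_2'(v_0)^jD_j(b,v_0,\zeta)\quad\text{if }i_1,\dots,i_j\ge i,\qquad\text{and}\quad0\quad\text{otherwise}.
\end{equation}

\emph{Step 4: differencing.}
Choose $j$ attaining the maximum in \eqref{Dj} at $(b,v_0,\zeta)$. Label the first $(j+1)L$ indices $i$, in lexicographic order, by pairs $(l,r)$ with $1\le l\le L$ and $0\le r\le j$. Call $a'_{l,0}$ a variable of class $0$, and for $r\ge1$ call $a_{l,r}$ a variable of class $r$. Fix all the other parameters, and confine each of these variables to an interval of length $\asymp\varpi_j$.

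We remove $\mathcal A$ by Fourier inversion. It then suffices to prove that $\mathcal E\ll K^{-1}$, where $\mathcal E$ is the mean of $e(K\Theta)$ times a product of unimodular functions of the individual variables. Apply the Cauchy--Schwarz inequality $j$ times, duplicating the variables of classes $1,\dots,j$ in turn. This removes the unimodular functions and gives
\begin{equation}\label{box}
|\mathcal E|^{2^j}\le\E\big|\E_0\,e(\Psi)\big|,\qquad\Psi=K\Delta_1\cdots\Delta_j\Theta .
\end{equation}
Here $\E_0$ is the mean over class $0$, and $\Delta_r$ is the difference between two independent copies $(\tilde a_{l,r})_l$ and $(a_{l,r})_l$ of class $r$. The corresponding polynomials differ by $(\tilde a_{l,r}-a_{l,r})\mathsf e+O(\varpi_j^2)$.

As a function of $(P_{l,0})_l$, the phase $\Psi$ is $O(K\varpi_j^j)=O(\varpi_j^{-3/2})$. Write $P_{l,0}$ as a constant plus $\varpi_jp_l$. Then $p_l=x_l\mathsf e'+O(\varpi_j)$, where $x_l$ is uniform on an interval of length $\asymp1$. By Taylor's formula,
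\[
\Psi=\text{const}+\sum_l\Psi_l(p_l)+\Psi^*(p_1,\dots,p_L),
\]
with linear forms $\Psi_l=O(\varpi_j^{-1/2})$ and a smooth function $\Psi^*=O(\varpi_j^{1/2})$. By \eqref{mixed},
\[
\Psi_l(\mathsf e')=\varpi_j^{-1/2}\Big(\xi_2'(v_0)^jD_j\prod_{r=1}^jS_{l,r}+O(\varpi)\Big),\qquad
S_{l,r}=\frac1{\varpi_j}\sum_{l'\ge l}(\tilde a_{l',r}-a_{l',r}).
\]
Call $l$ \emph{good} if $|S_{l,r}|\ge\varpi^{1/(8j)}$ for all $r$. For good $l$, \eqref{Dj} gives $|\Psi_l(\mathsf e')|\gg\varpi^{-1/4}$.

Multiply $e(\Psi^*)$ by a fixed cutoff and apply Fourier inversion. The frequencies larger than $\varpi^{-1/8}$ are negligible. For each of the others, the mean $\E_0$ factors as a product over $l$. The factor for a good $l$ is $O(\varpi^{1/4}+\varpi_j^{1/2})=O(\varpi^{1/4})$. Hence
\[
\E_0\,e(\Psi)\ll\prod_{l=1}^L\big(\varpi^{1/4}+\mathbf 1_{l\text{ not good}}\big).
\]
The $S_{l,r}$ are obtained from the independent variables $(\tilde a_{l,r}-a_{l,r})/\varpi_j$ by a unipotent linear map. They therefore have a bounded joint density with bounded support. Integrating the last product against this density, we deduce from \eqref{box} that
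\[
|\mathcal E|^{2^j}\ll\varpi^{L/(8j)}\le K^{-2^j}.
\]
This proves \eqref{symbol}, and with it the lemma.\qed

\subsection{Proof of Lemma \ref{counting}}
A point $g_1\in\Gamma g$ is determined modulo $\Gamma_H$ by the last column $\p$ of $g_1^{-1}$ and the bottom row $\q$ of $g_1$. These vectors lie in the dual lattices $\mathcal L=g^{-1}\Z^3$ and $\mathcal L^*=\Z^3g$, and $\q\p=1$. For $g_1=x_1g_sb_1$ we have
\begin{equation}\label{pq}
\p=Xb_1^{-1}(-1,0,s^{-2})^{\mathsf T},\qquad\q=Y(0,0,1)b_1 .
\end{equation}

(1) In this part only, put $X=s'\kappa$, $Y=s'/\kappa$ and $P=XY=s'^2$. Let $g=xg_{s'}$, with associated vectors $\p_0,\q_0$. We count the solutions of $\q\p=1$ with $|\p|\ll X$ and $|\q|\ll Y$.

Define the height of a planar lattice to be its covolume divided by the square of its first minimum. The lattice $\mathcal L\cap\q_0^\perp$ has covolume $Y$, and we call its height $h$. The lattice $\mathcal L^*\cap\p_0^\perp$ has covolume $\asymp X$, and we call its height $h'$. These two lattices are the images of $x^{-1}\Z^2$ and $\Z^2x$ under linear maps of distortion at most $2s'$ that do not depend on $x$. So $h+h'=\mathfrak h_{s'}(x)$ for suitable $h_\pm$.

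A disc of radius $\varrho$ contains $O(1+h\varrho^2/Y)$ points of a coset of $\mathcal L\cap\q_0^\perp$. Hence there are $O(1+hP^2Y^{-3})$ solutions with $\q=\pm\q_0$. In the same way, there are $O(1+h'P^2X^{-3})$ solutions with $\p=\pm\p_0$.

For the other solutions, take a reduced basis of $\mathcal L$ with lengths $\ell_1\le\ell_2\le\ell_3$, together with its dual basis. The equation becomes
\[
p_1q_1+p_2q_2+p_3q_3=1,\qquad p_i\ll X/\ell_i,\quad q_i\ll Y\ell_i .
\]
Each product is $O(P)$. A nonzero product arises in $O(P^\eps)$ ways. The product $p_iq_i=0$ arises in $O(PE_i)$ ways, where $E_i=1+1/(Y\ell_i)+\ell_i/X$. There are $O(P^{2-i})$ triples of products with exactly $i$ zeros. The number of solutions is therefore $O(P^{2+\eps}E_1E_2E_3)$.

We may assume that $1/Y\ll\ell_2\ll X$, since otherwise every solution has $\q=\pm\q_0$ or every solution has $\p=\pm\p_0$. Then $E_2\ll1$. Since $\ell_2\ll(Yh)^{1/2}$, we also get $Y^{-3}\ll h$. If $Y\ell_1<1$, the first basis vector lies in $\q_0^\perp$. So in all cases
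\[
E_1\ll1+(h/Y^3)^{1/2}\ll h ,
\]
and dually $E_3\ll1+(h'/X^3)^{1/2}\ll h'$. As $XY\ge1$, we conclude that $E_1E_3\ll h+h'+(hh')^{1/2}$. This proves (1).

(2) Multiply on the right by $b_2^{-1}$, and use the notation of (1) with $s'=s$ and $x=x_2$. By \eqref{pq}, $\p$ lies in a coset of $\mathcal L\cap\q_0^\perp$, within $O(t^\eps X/K)$ of $\p_0$. This radius is $O(1)$, because $X\le s^2$. Since $Y\ge1$, there are $O(h)$ such points.

(3) The successive minima of $\mathcal L$ and $\mathcal L^*$ are $\hh^{O(1)}$, and we suppress factors $t^\eps\hh^{O(1)}$. Let $\q_1$ belong to $g_1$, and let $(\p,\q)$ belong to $g_2$. By \eqref{pq}, $\q_1\p=b_{33}-s^2b_{31}\ll\eta s^2$.

For given $\q\ne\pm\q_1$, the point $\p$ lies in a coset of $\mathcal L\cap\q^\perp$. It also lies in a rectangle with sides $O(X)$ and $O(\eta s^2|\q|/|\q\wedge\q_1|)$. If $\ell(\q)$ denotes the first minimum of $\mathcal L\cap\q^\perp$, the number of $\p$ is
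\[
\ll\frac{\eta s^2X}{|\q\wedge\q_1|}+\frac X{\ell(\q)}+1 .
\]
The vectors $\q\wedge\q_1$ are nonzero, have length $O(Y^2)$, and lie in the lattice $\mathcal L\cap\q_1^\perp$ of covolume $\asymp Y$. Each of them occurs $O(1)$ times. Hence $\sum_\q|\q\wedge\q_1|^{-1}\ll Y$.

We have $\ell(\q)\ll Y^{1/2}$, and a primitive $\mathbf y\in\mathcal L$ of length $O(Y^{1/2})$ is orthogonal to $O(Y^2/|\mathbf y|)$ of the primitive vectors $\q$. Hence $\sum_\q\ell(\q)^{-1}\ll\sum_{\mathbf y}Y^2|\mathbf y|^{-2}\ll Y^{5/2}$. The total is
\[
\ll\eta s^4+XY^{5/2}+Y^3\ll\eta s^4+Ms^{7/2}\ll M\eta s^4 .
\]
This proves (3).\qed

\subsection{Proof of Lemma \ref{spread}}
A left translate of a fixed compact subset of $G$ contains $O(\hh^{O(1)})$ points of $\Gamma g$. Therefore
\begin{equation}\label{total}
\sum_{\mathcal C}n_{\mathcal C}(x)\ll\hh^{O(1)}J .
\end{equation}

\textit{Case 1: $Y<t^{1/100}$.} Take $J=t^{1/10}$. We have $xg_s\n(0,\theta_2,\theta_3)\in\Gamma xg_s$ whenever $(\theta_3,\theta_2)$ lies in the lattice
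\[
\mathcal L_x=R^{-1}\diag(s^2,s)\,x^{-1}\Z^2,
\]
which has covolume $Y^3$. So for fixed $\vartheta_1$ and $b_1$, the pairs $(\vartheta_3,\vartheta_2)\in\R^2$ with $xg_s\n(\vartheta)b_1\in\Gamma g$ form a union of cosets of $\mathcal L_x$.

The lattice $\diag(1/J,1/\rho)\mathcal L_x$ has covolume at most $t^{-1/20}$. It has a basis of vectors of length at most $1/10$, unless its height is $\gg t^{1/20}$. The exceptional $x$ form a set of measure $O(t^{-1/20})$. For all other $x$, any two $J\times\rho$ rectangles contain comparable numbers of points from each coset of $\mathcal L_x$.

Let $m_{\mathcal C}$ be a large constant times the mean of $n_{\mathcal C'}$ over the column of $\mathcal C$. Let $r_{\mathcal C}$ be the restriction of $n_{\mathcal C}$ to the exceptional set. By \eqref{total}, $\|r_{\mathcal C}\|_2\ll\rho^{-O(1)}t^{-1/40}J$. This suffices if $\gamma_0$ is small.

\textit{Case 2: $Y\ge t^{1/100}$.} Then $Z=\min(X,Y)\ge t^{1/100}$. Take $J=t^{1/300}$. Let $g_{\mathcal C}$ be the value of $\n(\vartheta_1,\vartheta_2,0)b_1$ at the centre of $\mathcal C$. Use a left-invariant metric on $G$, and let $C$ be a large constant. Take a nonnegative bump function of width $O(\rho)$ which equals $1$ on the ball of radius $C\rho$ about $gg_{\mathcal C}^{-1}$. Let $\mathsf F$ be its $\Gamma$-periodization, and put
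\[
\mathsf A(g')=\int_0^{2J}\mathsf F\big(g'\n(0,0,\tau)\big)\dd\tau .
\]
The mean of $\mathsf A$ over $\Gamma\bs G$ is $\overline{\mathsf A}\ll\rho^8J$.

We use the decay of matrix coefficients for ${\rm SL}_3(\R)$; see \cite[Section 3]{KS}. It states that a smooth function $\mathsf F_0$ of mean zero on $\Gamma\bs G$ satisfies $\langle g'\mathsf F_0,\mathsf F_0\rangle\ll\|g'\|^{-2c_0}\mathcal S(\mathsf F_0)^2$, with an absolute constant $0<c_0<1/2$ and a fixed Sobolev norm $\mathcal S$. Consequently
\begin{equation}\label{variance}
\|\mathsf A-\overline{\mathsf A}\|_2^2\ll\rho^{-O(1)}J^{2-2c_0}.
\end{equation}

Let $b'\in B$ have $|b'|_*\le1/Z$ and diagonal entries within $\rho$ of $1$. Since $J^2/Z\ll\rho$, we have
\[
b'\n(0,0,\tau)=\n(0,0,\vartheta_3)\big(I+O(\rho)\big)\qquad\text{if }0\le\vartheta_3\le J\text{ and }|\tau-\vartheta_3b'_{33}/b'_{11}|\le\rho .
\]
Each solution counted by $n_{\mathcal C}(x)$ therefore contributes at least $\rho$ to $\mathsf A(xg_sb')$. So we may take
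\[
m_{\mathcal C}=\rho^{-1}\overline{\mathsf A}\ll\rho^7J,\qquad r_{\mathcal C}(x)=\rho^{-1}\,\E_{b'}\big|\mathsf A(xg_sb')-\overline{\mathsf A}\big| .
\]
Using translates of a single bump function, we arrange that $m_{\mathcal C}$ is the same for all $\mathcal C$.

Put $s'=s/Z=\max(\kappa,1/\kappa)$. Then $g_sb'=g_{s'}b''\diag(1/Z,1,Z)$, where $b''$ runs over a set of measure $\asymp\rho^2$ inside a fixed compact subset of $B$. On the set where $\mathfrak h_{s'}(x)\le J^{c_0}$, the map $(x,b'')\mapsto\Gamma xg_{s'}b''$ is $O(t^\eps s'^4J^{c_0})$-to-one by Lemma \ref{counting}(1). Its Jacobian is $\asymp s'^4$ by \eqref{haar}. By \eqref{variance}, this set contributes $O(t^\eps\rho^{-O(1)}J^{2-c_0})$ to $\|r_{\mathcal C}\|_2^2$. The remaining $x$ have measure $O(J^{-c_0})$, and $r_{\mathcal C}\ll\rho^{-O(1)}J$, so they contribute no more. The lemma follows if $\gamma_0$ is small.\qed

\section{Proofs of the corollaries}\label{corollaries}

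\subsection{Proof of Corollary \ref{sharp}}
Approximate the indicator function by a smooth $V$ with $\triangle=t^{2/3}$. The two sums differ only in the terms with $r^2n$ in two intervals of length $O(Nt^{-2/3})=O(N^{4/5})$. The Rankin--Selberg asymptotics for $\sum_{r^2n\le x}|\lambda_\pi(n,r)|^2$ and $\sum_{n\le x}|\lambda_f(n)|^2$ have error terms $O(x^{4/5+\eps})$ and $O(x^{3/5})$; see \cite[Section 3]{LS}. By the Cauchy--Schwarz inequality, the difference is $O(N^{4/5+\eps})=O(tN^{1/2})$.

\subsection{Proof of Corollary \ref{subconvex}}
By the approximate functional equation \cite[Theorem 5.3]{IK}, it suffices to bound $N^{-1/2}\mathscr S(N)$ for $N\le|t|^{3+\eps}$, with $\varphi(x)=\pm(\log x)/2\pi$ and $\triangle=1$. Theorem \ref{main} gives $O(|t|^{6/5-\delta+\eps})$, and we replace $\delta$ by $\delta/2$.

\subsection{Proof of Corollary \ref{partial}}
Let $\lambda(n)$ be the coefficients of $L(s,\pi\otimes f)$, and let $1\le N_0\le x$. Under the Ramanujan--Petersson conjecture, the formula of Friedlander and Iwaniec \cite{FI}, as applied to $\pi\otimes f$ in \cite[Section 1]{LS}, gives
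\[
\sum_{n\le x}\lambda(n)\ll x^{5/12}\sum_\pm\Big|\sum_{n\le N_0}\lambda(n)n^{-7/12}e\big(\pm6(nx)^{1/6}\big)\Big|+x^{5/6+\eps}N_0^{-1/6}.
\]
On a dyadic block $n\asymp N$, apply Corollary \ref{sharp} with $\varphi(y)=\pm6y^{1/6}$ and $t=(xN)^{1/6}$, noting that $N\le t^3$. By partial summation, the right side is
\[
\ll x^{37/60-\delta/6}N_0^{7/60}+x^{5/6+\eps}N_0^{-1/6}.
\]
The choice $N_0=x^{(13+10\delta)/17}$ makes this $O(x^{12/17-5\delta/51+\eps})$.

\appendix
\section{Estimates for exponential integrals}

Here all phases and amplitudes are $O(1)$, and the amplitudes are supported in a fixed compact set. The first lemma is \cite[Theorems 7.7.1, 7.7.5 and 7.7.6]{Hor2}.

\begin{lemma}\label{stationary}
Let $I=\int_{\R^d}A\,e(K\Phi)$. If $|\nabla\Phi|\gg1$ on the support of $A$, then $I\ll_jK^{-j}$ for every $j$. If $\Phi$ has a unique critical point $y_0$ near the support, and $|\nabla\Phi(y)|\gg|y-y_0|$, then $I$ has an asymptotic expansion
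\[
I\sim K^{-d/2}e(K\Phi(y_0))\sum_{i\ge0}K^{-i}(\mathscr D_iA)(y_0).
\]
The $\mathscr D_i$ are differential operators that depend smoothly on any parameters, and $\mathscr D_0$ is $|\det\Phi''(y_0)|^{-1/2}$ times an eighth root of unity.
\end{lemma}

The second is a form of H\"ormander's $L^2$ bound for Fourier integral operators \cite{Hor1}.

\begin{lemma}\label{hormander}
Let $\mathcal B$ be as in \eqref{form}, but with $\theta\in\R^d$ for some $d\ge0$. Suppose that
\[
|\nabla_\theta\Phi|+|\det\partial_{(v,\theta)}\partial_{(v',\theta)}\Phi|\gg1
\]
on the support of $A$. Then $\mathcal B(F,F')\ll K^{-(d+1)/2}\|F\|_2\|F'\|_2$.
\end{lemma}

\begin{proof}
We may assume that $A$ has small support and that the determinant is $\gg1$ there. Write $\mathcal B(F,F')=\langle UF,F'\rangle$. The kernel of $U^*U$ at $(v_0,v_1)$ is an integral over $(v',\theta,\theta')$ with phase $K(\Phi(v_1,v',\theta+\theta')-\Phi(v_0,v',\theta))$. Its gradient in $(v',\theta)$ has size $\asymp K(|v_1-v_0|+|\theta'|)$, and its higher derivatives in these variables are no larger. Integration by parts bounds the kernel by $O(K^{-d}(1+K|v_1-v_0|)^{-2})$. Schur's test finishes the proof.
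\end{proof}

\end{document}
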